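\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hF}{\widehat{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rk}{rk}

\title{The classification of braid group actions on free groups of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 10^{4}$ and $m\leq n$. We prove that a homomorphism from the braid group $B_n$ to $\Aut(F_m)$ or $\Out(F_m)$ is either abelian on the pure braid group or, up to a commuting automorphism, induced by one of three standard actions on a surface glued to a graph. Nothing is assumed about the images of the generators. This removes the locality hypothesis from Ito's classification of Wada-type representations, and gives the free group counterpart of Castel's theorem.
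\end{abstract}
\maketitle

\section{Introduction}

Let $B_n$ be the braid group, with standard generators $\sigma_1,\ldots,\sigma_{n-1}$ and pure braid subgroup $P_n$, and let $F_m$ be the free group of rank $m$. In the \emph{Artin representation} $B_n\to\Aut(F_n)$, the generator $\sigma_i$ acts by
\[ x_i\mapsto x_{i+1},\qquad x_{i+1}\mapsto x_{i+1}^{-1}x_ix_{i+1}. \]
Here and below, generators which are not mentioned are fixed. In what other ways can $B_n$ act on $F_n$?

Wada \cite{w} studied this question under a locality hypothesis: $\sigma_i$ replaces $x_i,x_{i+1}$ by a given pair of words in $x_i,x_{i+1}$. He found seven types of actions. Ito proved that there are no others \cite{i1}, and later allowed the words to depend on $i$ \cite{i2}. For mapping class groups no such hypothesis is needed: Castel \cite{ca} classified the actions of $B_n$ on surfaces of genus at most $n/2$, and his theorem has been extended in \cite{ckm,cm,ss}. For free groups, Formanek's work on linear representations \cite{f} implies that actions in rank $m\leq n-3$ are cyclic when $n\geq 7$. We know of no earlier classification of arbitrary actions in rank $n$.

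In this paper we drop locality altogether, and we also allow outer actions. We first describe the actions which occur. Let $\Sigma$ be a compact surface and $K$ a finite graph, possibly disconnected. Let $X=\Sigma\cup K$ be a connected space obtained by gluing along a map $\partial\Sigma\to K$. In each of the following cases $B_n$ acts on $X$ up to homotopy.

\begin{itemize}
\item[(I)] $\Sigma$ is the double cover of the disc branched at $n$ points, and the gluing map is arbitrary. The $\sigma_i$ act as the Dehn twists along the standard chain of curves, and $K$ is fixed.
\item[(II)] $\Sigma$ is the disc with $n$ holes and $K=K_0\sqcup C_1\sqcup\cdots\sqcup C_n$. The $i$-th hole wraps $d\geq1$ times around the circle $C_i$, and the outer boundary goes to an arbitrary loop in $K_0$. The generator $\sigma_i$ acts as the half twist exchanging $C_i$ and $C_{i+1}$, and $K_0$ is fixed.
\item[(III)] $\Sigma$ is the disc with $n$ holes. All the holes are glued along the same loop $c^d$ of $K$, and the outer boundary along an arbitrary loop. The generator $\sigma_i$ acts as the half twist followed by the rotation of the $i$-th hole through $2\pi\ell/d$, for a fixed $\ell\in\Z$, and $K$ is fixed.
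\end{itemize}

We call $\rho:B_n\to\Out(F_m)$ \emph{geometric} if some isomorphism $F_m\cong\pi_1(X)$ identifies it with one of these actions. For $\rho:B_n\to\Aut(F_m)$ we use a base point in the fixed part of $K$. If $\theta$ commutes with $\rho(B_n)$, then $\sigma_i\mapsto\rho(\sigma_i)\theta$ is again a homomorphism, called a \emph{transvection} of $\rho$ as in \cite{ca}.

\begin{thm}[Classification of actions of rank at most $n$]
\label{thm:main}
Let $n\geq10^{4}$ and $m\leq n$, and let $\rho$ be a homomorphism from $B_n$ to $\Aut(F_m)$ or to $\Out(F_m)$. Then either $\rho(P_n)$ is abelian, or $\rho$ is a transvection of a geometric action.
\end{thm}

In particular, every faithful action comes from a surface. Type (I) contains the representation of Perron and Vannier \cite{pv}. In the numbering of \cite{i1}, Wada's actions (5), (6), (9) have finite image, (8), (10), (11) are of type (I), and (7) with non-zero exponent is of type (II); see \cite{cp} for their topological interpretation. In rank $n$ the planar types can be written out, and they include actions which are not in Wada's list.

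\begin{cor}[Actions on $F_n$]
\label{cor:list}
Let $n\geq 10^4$, and let $\rho:B_n\to\Aut(F_n)$ be non-abelian on $P_n$. Up to isomorphism and transvection, $\rho$ is of type {\rm(I)} or appears in the following list, where $d\geq1$, $j\geq0$ and $\ell\in\Z$.
\begin{enumerate}
\item The action $x_i\mapsto x_{i+1}$, $x_{i+1}\mapsto x_{i+1}^{-d}x_ix_{i+1}^{d}$.
\item The Artin action on $\langle x_1,\ldots,x_n,t\mid x_1\cdots x_n=t^j\rangle$.
\item The action $t_i\mapsto t_{i+1}$, $t_{i+1}\mapsto t_{i+1}c^{-d}t_{i+1}^{-1}t_ic^{\ell}$ on the free group $\langle c,t_1,\ldots,t_n\rangle$, restricted to $\langle c,\,t_1^{-1}t_2,\ldots,t_1^{-1}t_n\rangle$ or to $\langle t_1ct_1^{-1},\,t_2t_1^{-1},\ldots,t_nt_1^{-1}\rangle$.
\end{enumerate}
\end{cor}

\begin{cor}[Closed surfaces]
\label{cor:mcg}
Let $g\geq5000$ and $m\leq2g+2$. Every homomorphism from the mapping class group of the closed orientable surface of genus $g$ to $\Out(F_m)$ is trivial.
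\end{cor}

We have not tried to lower the bound on $n$, and we do not list the virtually abelian actions of the first alternative.

The difficulty is that no surface is given in advance. We find one for a braid subgroup on few strands, identify its action using \cite{ca,km,ss}, and then glue such surfaces together. Several ideas are borrowed. Lemma \ref{lem:virtual} is a relative Stallings theorem in the spirit of \cite{hk}. Our use of commuting subgroups is modelled on \cite{hw}, and Lemma \ref{lem:growth} adapts Bridson's argument on translation lengths of Dehn twists \cite{br}. The construction of a surface inside a product of trees goes back to \cite{fp,g}.

\section{Classification}

A \emph{block} is a subdisc $A$ of the $n$-punctured disc, up to isotopy, and $|A|$ is its number of punctures. We write $B_A$ for its braid group, $G_A=[B_A,B_A]$, and $z_A$ for its full twist. The round block containing the punctures $i,\ldots,j$ is $[i,j]$, and the subscript $[1,k]$ is shortened to $k$. By $A^c$ we mean any block disjoint from $A$ which contains the remaining punctures. We use the following facts on braids.

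\begin{itemize}
\item[(B1)] For $k\geq7$, the group $G_k$ is finitely generated, perfect, generated by the $G_{[i,i+4]}$, and has no proper subgroup of index less than $k$. The only non-cyclic transitive action of $B_k$ on fewer than $2k$ points is the action on the punctures \cite{lin}.
\item[(B2)] The lantern relation reads $z_{j+1}z_{j-1}=z_jz_j'\sigma_j^2$, where $z_j'=\sigma_jz_j\sigma_j^{-1}$.
\item[(B3)] $[P_n,P_n]$ is the normal closure of $\kappa=[\sigma_1^2,\sigma_2^2]$. The stabilizer of $[1,j]$ and $\sigma_j^2$ generate a group containing $P_n$.
\item[(B4)] Consider the group of braids which fix one or two given punctures, or which are supported outside a given block. If a block $A$ containing the remaining punctures has $|A|\geq7$, then the commutator subgroup of this group is the normal closure of $G_A$, and so is perfect.
\end{itemize}

Actions on a free group $V$ are outer actions unless stated otherwise, and a \emph{lift} is a homomorphism to $\Aut(V)$ inducing the given action. Splittings are non-trivial. We put $H(V)=H_1(V;\Q)$. A family of conjugacy classes or laminations \emph{fills} $V$ if no proper free factor system carries it. A non-trivial conjugacy class is \emph{periodic} if its orbit is finite. We use the following facts on free groups.

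\begin{itemize}
\item[(F1)] The kernel of $\Out(V)\to GL(H(V))$ is residually torsion-free nilpotent \cite{bl}. So a perfect group acting unipotently on $H(V)$ acts trivially on $V$. Also, an automorphism fixing a subset which spans $H(V)$ is the identity, since that subset generates the Malcev completion.
\item[(F2)] For $\Phi\in\Out(V)$ we have $\sum\max(0,\rk\Fix\phi-1)\leq\rk V-1$, where $\phi$ runs over the representatives of $\Phi$ up to conjugation by inner automorphisms \cite{bh}.
\item[(F3)] $\Phi$ has at most $\frac34\rk V$ attracting laminations \cite{l2}, and has none exactly when it grows polynomially. The stabilizer of such a lamination $\Lambda$ has a homomorphism $PF_\Lambda$ to $\Z$, which is positive exactly on the elements for which $\Lambda$ is attracting \cite{bfh}. By the laminations of a group we mean those of its elements. They are carried by the vertex groups of any invariant free or cyclic splitting.
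\item[(F4)] Let $\Gamma\leq\Out(V)$ be finitely generated and trivial on $H_1(V;\Z/3)$. Its periodic classes are fixed. If its laminations do not fill $V$, it preserves a free splitting. If $\mathcal F$ is a maximal proper invariant free factor system and some lamination is not carried by $\mathcal F$, then $\Gamma$ contains an element which is fully irreducible relative to $\mathcal F$ \cite[Theorems B, E, C]{hm}. Such elements are exactly the loxodromic isometries of the relative free factor graph, which is hyperbolic \cite{gh}.
\item[(F5)] Suppose that the periodic classes of a finitely generated $\Gamma\leq\Out(V)$ fill $V$. They are the classes in finitely many finitely generated subgroups on which $\Gamma$ acts virtually trivially. The canonical cyclic JSJ decomposition relative to these subgroups is invariant under the normalizer of $\Gamma$. At each vertex, either the stabilizer in $\Gamma$ acts through a finite group, or the vertex is a compact surface, attached along boundary components, on which the stabilizer acts by homeomorphisms \cite{gl}.
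\item[(F6)] A linearly growing $\Phi$ has a power $\Psi$ which is a Dehn twist, with a canonical bipartite splitting \cite{cl,klv}. The vertex groups are the non-abelian groups $\Fix\psi$, for $\psi\in\Psi$, and the maximal cyclic groups $\langle w\rangle$ lying in at least two of them. The edges at $\langle w\rangle$ correspond to representatives $\mathrm{ad}_w^{\,j}\circ\psi$ with distinct \emph{exponents} $j$.
\end{itemize}

We begin with three general lemmas.

\begin{lem}
\label{lem:virtual}
If $\Gamma\leq\Out(V)$ has a finite orbit of free splittings, then it preserves a free splitting.
\end{lem}
\begin{proof}
An oriented edge of a free splitting determines a clopen subset of $\partial V$. Let $\mathcal W$ be the family of such sets coming from the finite orbit. The group $V$ acts freely on $\mathcal W$ with finitely many orbits. A clopen set is determined by a finite subtree of a Cayley tree, and sets with disjoint subtrees do not cross. So each member of $\mathcal W$ crosses finitely many others, and finitely many members lie between two given ones.

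It follows that the cube complex dual to $\mathcal W$ has a connected $1$-skeleton in which each hyperplane meets finitely many edges. The preimage of $\Gamma$ in $\Aut(V)$ acts on this graph, and $V$ acts freely and cofinitely on its edges. By Dunwoody's theorem \cite{d}, there is a finite edge cut with two infinite sides which is nested with all its translates. These translates define a tree. Its edge stabilizers in $V$ are trivial. Both sides of the cut contain $V$-translates of the cut, so $V$ has no fixed point. The minimal $V$-subtree is the required splitting.
\end{proof}

\begin{lem}
\label{lem:linear}
Suppose that $\Phi\in\Out(V)$ grows polynomially and that its centralizer has no finite orbit of free splittings. Then a power of $\Phi$ is trivial or a Dehn twist.
\end{lem}
\begin{proof}
Represent a power of $\Phi$ by a completely split train track map \cite{fh}. Suppose that some edge is neither fixed nor linear, and let $E$ be the highest such edge. No Nielsen path crosses $E$, and so no other edge is mapped over $E$. Thus $E$ defines an invariant one-edge free splitting $Y$.

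Take the lift of the map which fixes the initial vertex of a lift $\widetilde E$, and let $U\subset\partial V$ be the clopen set beyond $\widetilde E$. By \cite[Lemma 4.36]{fh}, $U$ contains exactly one non-repelling periodic point, the end of the ray generated by $\widetilde E$. If a translate of $Y$ under the centralizer has edges crossing $\widetilde E$, then it has finitely many, and a power of our lift fixes them. Such an edge cuts $U$ into two invariant clopen sets. Each of them contains a non-repelling periodic point, because all orbits in $\partial V$ are asymptotically periodic \cite{ll}. This is a contradiction. So the translates of $Y$ are pairwise compatible, hence finite in number, contrary to the hypothesis.
\end{proof}

\begin{lem}
\label{lem:hered}
Let a finitely generated group act on $W$, with periodic classes filling $W$. Let $V\leq W$ be a finitely generated subgroup on which the group acts by restricting suitable representatives. If the laminations of this action fill $V$, then so do its periodic classes.
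\end{lem}
\begin{proof}
The tree of (F5) induces an invariant decomposition of $V$ with trivial or cyclic edge groups. A finite index subgroup acts trivially on the vertex groups coming from non-surface vertices. The other vertices are compact cores of covers of surfaces, and their stabilizers act by homeomorphisms, so their boundary classes are periodic. A free factor system carrying the boundary of a compact surface carries the surface. Hence one which carries the periodic classes carries all laminations.
\end{proof}

\medskip
\noindent\textbf{Step 1: Homology and supports.}
Let $\rho$ be as in Theorem \ref{thm:main}, with $\rho(P_n)$ non-abelian, and write $F=F_m$. In the outer case put $\hF=F$. In the other case put $\hF=F*F_2$, with the trivial action on $F_2$. In both cases $\kappa$ acts non-trivially on $\hF$.

By (F1), $H_1(F;\mathbb C)$ has a composition factor of dimension greater than one. By Formanek \cite{f} and Sysoeva \cite{sy}, such an irreducible representation of dimension at most $n$ is a character $\sigma_i\mapsto y$ times either the non-trivial factor of a specialized Burau representation, or the monomial representation in which $\sigma_i$ has the block $\left(\begin{smallmatrix}0&u\\1&0\end{smallmatrix}\right)$ with $u\neq1$. Its dimension is at least $n-2$, so it is unique and its character is rational. Since $\sigma_1$ acts by an invertible integer matrix, all the parameters are $\pm1$. Thus the factor is $y\otimes M_n$, where $M_k$ is one of the following $B_k$-modules.
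\begin{itemize}
\item[(S)] The sum-zero subspace of the permutation module $\Q^k$.
\item[(T)] The monomial module with $u=-1$, of dimension $k$.
\item[(H)] The symplectic factor of the Burau module at $-1$, of dimension $2\lfloor\frac{k-1}2\rfloor$.
\end{itemize}
The image of $G_k$ is $\Alt_k$, an extension $2^{k-1}.\Alt_k$, or a lattice in the symplectic group \cite{ac}, respectively. As a $B_k\times B_{[k+1,n]}$-module, $H(F)$ has one factor coming from $M_k$, one coming from $M_{n-k}$, and otherwise one-dimensional factors on which all $\sigma_i$ act by the same scalar.

\begin{lem}
\label{lem:graph}
Let $k\geq40$. If $G_k$ preserves a free splitting of $\hF$, then it acts trivially on the quotient graph $\Delta$.
\end{lem}
\begin{proof}
We may assume that the vertices with trivial group have valence at least three. The module $H(\hF)$ is an extension of $H_1(\Delta;\Q)$ by $\bigoplus H(\hF_v)$, and its only non-trivial factor is $M_k$. A module induced from an $r$-dimensional one has at most $r$ trivial factors, and non-trivial orbits have at least $k$ elements. So the non-trivial vertex groups which are moved are cyclic, and there are at most $k+1$ of them.

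Suppose that $G_k$ acts non-trivially on $\Delta$. An automorphism of $\Delta$ which is trivial on homology and fixes the vertices with non-trivial group is the identity. Hence $M_k$ occurs in $H_1(\Delta;\Q)$ or in the span of the moved vertex groups. So we are in case (S) or (T), and $G_k$ acts on $\Delta$ through its image in $GL(M_k)$.

Let $e$ and $v$ be the numbers of moved edges and vertices. Then $2e\geq3(v-k-1)$. The non-trivial part of $H_1(\Delta;\Q)$ has dimension at least $e(1-1/k)-v$ and at most $k$. Thus $e\leq8k$, and the stabilizer of an oriented edge has index at most $16k<\binom k2$. Its image in $\Alt_k$ is therefore $\Alt_k$ or $\Alt_{k-1}$ \cite[Theorem 5.2A]{dm}. In the first case the stabilizer is all of $G_k$, since proper submodules of $2^{k-1}$ have order at most two. In the second case it has index at most $16$ in the stabilizer of a puncture. By (B1) and (B4), it then contains the commutator subgroup of the stabilizer of that puncture in $B_k$.

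Now take two edges of the tree with a common vertex $v$. By (B4), some perfect group containing $\kappa$ fixes their images in $\Delta$. It has two lifts, one fixing each edge. Both lifts act trivially on $\hF_v$, by (F1) and perfectness. So they differ by a homomorphism to the center of $\hF_v$, and they are equal. Consequently a representative of $\kappa$ which fixes one edge fixes the whole tree. Then $\kappa$ acts trivially on $\hF$, a contradiction.
\end{proof}

We need a fixed point property. If $G_k$ acts on a tree and $7\leq l\leq k/2$, then $G_l$ fixes a point. Otherwise $G_l$ contains a hyperbolic element, whose axis is preserved by a commuting conjugate of $G_l$. That conjugate is perfect, so it fixes the axis pointwise, which is absurd. Any two of the groups $G_{[i,i+4]}$ lie in a conjugate of $G_{10}$. So for $k\geq20$, Helly's property shows that $G_k$ itself fixes a point.

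\begin{prop}
\label{prop:support}
To each block $A$ with $40\leq|A|\leq n/7$ we can assign a conjugacy class of free factors $V_A$ of $F$, equivariantly and preserving inclusions, so that the following hold.
\begin{enumerate}
\item $\hF=\pi_1(R\cup Q)$, where $R$ and $Q$ are graphs meeting in finitely many points and $\pi_1(R)=V_A$. The group $G_A$ acts by homotopy equivalences which preserve $R$ and are the identity on $Q$. The same holds for $V_{A'}$ in place of $\hF$ if $A\subset A'$.
\item $G_A$ has no finite orbit of free splittings of $V_A$, and its laminations fill $V_A$.
\item $G_{A^c}$ acts trivially on $V_A$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a $G_A$-invariant free splitting of $\hF$ with the largest number of edges, or the trivial decomposition if there is none. By Lemma \ref{lem:graph} and (F1), $G_A$ acts non-trivially on exactly one vertex group $V_A$. Each edge at this vertex gives a lift $G_A\to\Aut(V_A)$, and the corresponding lifts at the other vertices are trivial by perfectness. This is (1) for $\hF$.

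If $V_A$ had an invariant free splitting, then each of these lifts would fix a point in it, and we could refine our splitting. So it has none, and (2) follows from Lemma \ref{lem:virtual} and (F4). In particular $V_A$ is elliptic in every invariant free splitting of $\hF$. This gives uniqueness, equivariance, monotonicity and $V_A\leq F$. Restricting the splitting to $V_{A'}$ completes (1).

Suppose that (3) fails. Then $H(V_A)$ contains both large factors, so $\rk V_A\geq n-4$. Take disjoint translates $A_1,\ldots,A_6$ of $A$. The smallest free factor system carrying $V_{A_1},\ldots,V_{A_j}$ is a single factor $W_j$, of rank between $n-4$ and $n$. Hence $W_{j-1}=W_j=:W$ for some $j\leq6$. Braids permute $A_1,\ldots,A_j$ arbitrarily, so any $j-1$ of the factors $V_{A_1},\ldots,V_{A_j}$ fill $W$.

Let $\Gamma_i\leq G_{A_i}$ be the kernel of the action on $H_1(F;\Z/3)$. Let $\mathcal F$ be a maximal proper free factor system of $W$ invariant under $\Gamma_1\times\cdots\times\Gamma_j$. At least two of the $\Gamma_i$ have a lamination not carried by $\mathcal F$. By (F4) the product contains a loxodromic element, and so one of its commuting components $g\in\Gamma_i$ is loxodromic. Thus $g$ is fully irreducible relative to $\mathcal F$. Let $\Lambda$ be its lamination outside $\mathcal F$. Choose $i'\neq i$ and $h\in\Gamma_{i'}$ with a lamination $\Lambda'$ outside $\mathcal F$.

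By (F3) and (B1), the perfect group $G_{A_i^c}$ fixes $\Lambda$, so $PF_\Lambda(h)=0$. Likewise $PF_{\Lambda'}(g)=0$. So $\Lambda$ and $\Lambda'$ are distinct attracting laminations of $gh$. They belong to different strata of a relative train track for a power of $gh$ which realizes $\mathcal F$. The lower one and $\mathcal F$ are then carried by a proper free factor system. The smallest such system is $g$-invariant and larger than $\mathcal F$, a contradiction.
\end{proof}

For $i\leq n-3$ put $\tau(\sigma_i)=\rho(\sigma_i\sigma_{n-1}^{-1})$. This is an action of $B_{n-2}$ which agrees with $\rho$ on $G_{n-2}$.

\begin{lem}
\label{lem:growth}
For $2\leq k\leq n/7$, the element $\tau(z_k)$ grows polynomially on $F$. Moreover, the image of $P_n$ in $\Out(F)$ is not abelian.
\end{lem}
\begin{proof}
We first show that $G_n$ fixes each lamination $\Lambda$ of $\rho(z_k)$. Let $O$ be the group of braids supported outside $[1,k]$. It has $z_k$ in its center, so the orbit $O\Lambda$ is finite, and $G_{[k+1,n]}$ fixes each member. Let $\lambda:O\to\Z$ be the transfer of $PF_\Lambda$. Then $\lambda(z_k)>0$. By (B2), $\lambda(z_j)$ is a polynomial in $j\in[k,n]$ of degree at most two. So $\lambda(z_j)\neq0$ for some $j\geq n-2$, and some member of $O\Lambda$ is a lamination of $\rho(z_j)^{\pm1}$. By (F3) and (B1) it is fixed by $G_j$, and hence by $G_n$. Since $G_n$ is normal, it fixes $\Lambda$ too.

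Now let $g\in G_n$ act as a product of commuting conjugates of elements $\rho(z_k)^{\pm1}$ with $k\leq n/7$. By additivity of $PF$, a lamination $\Lambda$ of $g$ is a lamination of one of the factors. So the perfect group $G_n$ fixes it, and $PF_\Lambda(g)=0$, which is absurd. Hence $g$ grows polynomially. This applies to $\tau(z_k)$. If the image of $P_n$ were abelian it would apply to all of $G_n\cap P_n$, contradicting Proposition \ref{prop:support}(2).
\end{proof}

Until the end of Step 3, braids act through $\tau$ and blocks have at most $1400$ punctures. Put $r_k=\rk V_k$. By Proposition \ref{prop:support}(3), a braid supported in a block disjoint from $A$ acts trivially on $V_A$. The description of $H(F)$ gives
\begin{equation}
\label{eqn:rank}
\dim M_k\leq r_k\leq n-\dim M_{n-k}.
\end{equation}
It also shows that for $N\geq k$ the $B_k$-module $H(V_N)$ has the factor $M_k$ once, and otherwise only trivial factors.

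\begin{lem}
\label{lem:span}
Let $k\geq40$.
\begin{enumerate}
\item $H(V_k)$ is not $\sigma_k$-invariant. In particular, $r_{k+1}>r_k$.
\item Suppose that $r_{j+1}=r_j+1$ for $k\leq j<N$, and write $V_{k+1}=V_k*\langle x\rangle\leq V_N$. For $b\in B_{[k+1,N]}$, let $\hat b\in\Aut(V_N)$ be the representative fixing $V_k$ pointwise. Then $V_k$ and the elements $\hat b(x)$ span $H(V_N)$.
\item Suppose also that a power of $z_k$ has a representative $\zeta$ fixing $V_k$ pointwise. Then there are $u,v\in V_k$, with $B_k$-invariant conjugacy classes, such that $\zeta(\hat b(x))=u\,\hat b(x)\,v$ for all $b$. If $u=v=1$, then $\zeta$ is trivial on $V_N$.
\end{enumerate}
\end{lem}
\begin{proof}
If $H(V_k)$ were $\sigma_k$-invariant, it would be a $B_n$-module on which $G_{[k+1,n]}$ acts trivially and $G_k$ does not. This is impossible, which proves (1). In (2) we get $H(V_{j+1})=H(V_j)+\sigma_jH(V_j)$, and the assertion follows by induction.

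Elements of $B_k$ have representatives which preserve $V_k$ and send $x$ into $V_kxV_k$. Write $\zeta(x)=uxv$. These representatives and the $\hat b$ commute with $\zeta$, because the commutators are inner and trivial on $V_k$. This gives the first assertion of (3), and (F1) gives the second.
\end{proof}

By Proposition \ref{prop:support}(2) and Lemmas \ref{lem:linear} and \ref{lem:growth}, a power of $z_k$ acts on $V_k$ trivially or as a Dehn twist. We say that $G_l$ \emph{acts geometrically} on a free group if its action is the restriction of a geometric action of $B_l$ in which $\Sigma$ is $\pi_1$-injective. This property passes to smaller $l$, by absorbing the rest of the surface into $K$.

\medskip
\noindent\textbf{Step 2: The symplectic case.}

\begin{prop}
\label{prop:H}
In case {\rm(H)}, $G_k$ acts geometrically on $V_k$ for $k=101$ or $k=103$.
\end{prop}
\begin{proof}
Let $k$ be odd, so that $z_k$ acts on $M_k$ as $-1$.

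\begin{claim}
\label{claim:inv}
Let $B_k$ act on a free group $W$ of rank at most $k+2$, with $z_k$ of finite order. Suppose that $M_k$ is a factor of $H(W)$, and that the other eigenvalues of $z_k$ are $1$. Then $\rk W=k-1$.
\end{claim}
\begin{proof}[Proof of Claim]
By (F1), $z_k$ has order two. The preimage $O\leq\Aut(W)$ of $\langle z_k\rangle$ has the form
\[ O=(\Z/2\times L_1)*\cdots*(\Z/2\times L_q)*F_p \]
with $L_i$ free \cite{ds}. The dimensions of the eigenspaces of $z_k$ give $q+p=k$ and $p+\sum\rk L_i\leq3$.

Suppose that $G_k$ fixes the $q$ conjugacy classes of involutions. Then it acts unipotently on $H_1(O;\Z/2)$. So it acts through a $2$-group on the finite $2$-group $O/W^2[W,W]$, and hence trivially on $H_1(W;\Z/2)$. This is impossible, as the level two congruence subgroup is residually a $2$-group. Therefore $q=k$ and the classes are permuted transitively. It follows that $p=0$ and all the $L_i$ are trivial.
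\end{proof}

By (\ref{eqn:rank}), $r_k\leq k+2$. If $z_k$ has finite order on $V_k$, put $W_k=V_k$. Otherwise consider the splitting of (F6). Since $M_k$ is irreducible under every finite index subgroup, it occurs in the homology of a vertex group $W_k$. This vertex is unique by the rank bound.

The element $z_k$ acts unipotently on the homology of the quotient graph. It also acts unipotently on the sum, over the other leaves, of the homology of the vertex group modulo its edge group. So it fixes all leaves and is trivial on the graph. It does not invert an edge group, since that would reverse the exponents. The kernel of $H(W_k)\to H(V_k)$ lies in the span of the edge groups, so Claim \ref{claim:inv} applies. Thus in both cases $H(W_k)=M_k$.

We show that $W_{101}$ or $W_{103}$ has a periodic class. If $W_k\neq V_k$, an edge group provides one. Otherwise $r_{101},r_{102},r_{103}$ are $100,101,102$. By Claim \ref{claim:inv}, $z_{101}$ has infinite order on $V_{103}$. So Lemma \ref{lem:span}(3) provides a periodic class in $V_{101}$.

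For this $k$ the periodic classes fill $W_k$, by irreducibility. The module $M_k$ occurs in the homology, modulo the boundary, of a surface vertex $S$ of (F5). As $\chi(S)\geq2-k$, the surface $S$ is orientable of genus $(k-1)/2$ with one boundary component. Refining the splitting of $V_k$, we get a $B_k$-invariant decomposition $V_k=\pi_1(S)*_{\pi_1(\partial S)}W'$. By (F1), $G_k$ acts trivially on $W'$.

Castel's theorem \cite{ca} says that for $k\geq6$, a non-cyclic orientation-preserving action of $B_k$ on a surface of genus at most $k/2$, fixing each boundary component, is a transvection of the action by twists along a chain. So the action of $G_k$ differs from one of type (I) by a homomorphism to the group of twists along $\partial S$. This homomorphism is trivial.
\end{proof}

\medskip
\noindent\textbf{Step 3: The permutation cases.}
We now assume (S) or (T).

\begin{lem}
\label{lem:cable}
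Let $N\geq j+k+1$ and $j>k+1$. A subgroup of $B_N$ which contains the stabilizer of $[1,j]$ and the four twists $z_{[j-a+1,j+b]}$, $a,b\in\{k,k+1\}$, contains $P_N$.
\end{lem}
\begin{proof}
By conjugation, it contains the twist of every block which meets the boundary of $[1,j]$ in one arc and has $k$ or $k+1$ punctures on each side. Take such a block with $k$ punctures on each side, running parallel to the arc of $\sigma_j$. Enlarging it by the puncture $j$, the puncture $j+1$, or both, gives three more such blocks. The lantern relation expresses $\sigma_j^2$ by these four twists. Now apply (B3).
\end{proof}

\begin{lem}
\label{lem:rank}
For $40\leq k\leq700$ we have $r_k\leq k$.
\end{lem}
\begin{proof}
Otherwise (\ref{eqn:rank}) and Lemma \ref{lem:span} show that we are in case (S), that $m=n$, and that $r_l=l+1$ for all $l\geq k$. Filter $H(F)$ with quotients $M_n$ and a line. For $|A|\geq k$, the graded space of $H(V_A)$ lies in the sum of that line and the $G_{A^c}$-invariants of $M_n$. By dimension it equals this sum. Hence for disjoint such blocks with $s$ punctures in total, the spaces $H(V_A)$ span a space of dimension at least $\min(n,s+1)$.

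Partition all the punctures into consecutive blocks $A_1,A_2,\ldots$ with sizes between $k$ and $2k$. Let $\beta=[z_{A_1\cup A_2},z_{A_2\cup A_3}]$. By (B4), $\beta$ acts trivially on each $V_{A_i}$. Group the blocks according to the class of the representative of $\beta$ which fixes $V_{A_i}$. If there are two or more groups, the sum in (F2) is at least $n$, which is impossible. So one fixed subgroup spans $H(F)$, and $\beta$ is trivial in $\Out(F)$.

By Lemma \ref{lem:cable}, $z_j$ is then central in the image of $P_n$ for $j=2k+1,2k+2,2k+3$. By (B2) so are all conjugates of $\sigma_1^2$. This contradicts Lemma \ref{lem:growth}.
\end{proof}

The next proposition is the heart of the proof.

\begin{prop}
\label{prop:fill}
The periodic classes of $G_{100}$ fill $V_{100}$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{lem:hered}, for each $100\leq k\leq700$ the smallest free factor system $\mathcal Z_k$ carrying the periodic classes of $G_k$ in $V_k$ is proper.

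\begin{claim}
\label{claim:Z}
$\mathcal Z_k$ is empty, or consists of $k$ cyclic factors permuted transitively, or is a single cyclic factor. In the last case $r_k=k$ and we are in case {\rm(S)}. In all cases $z_k$ has finite order on $V_k$.
\end{claim}
\begin{proof}[Proof of Claim]
If a component is moved, we have the second case. An invariant component with non-trivial action would have rank at least $k-1$, hence corank one. It would then determine an invariant free splitting, which is excluded. So the action on $\mathcal Z_k$ is otherwise trivial, and its total rank is at most $r_k-\dim M_k\leq1$.

Suppose that a power of $z_k$ is a non-trivial Dehn twist. Its edge groups belong to $\mathcal Z_k$. There are fewer than $k$ non-abelian vertices, so each is invariant. In the second case, one of them contains conjugates of all $k$ cyclic factors. In the third case, $G_k$ fixes the edges at the unique cyclic vertex, as their exponents are distinct. So it fixes the graph, and the image of the homology of some vertex contains both $M_k$ and the class of the edge group. In either case a vertex group spans $H(V_k)$, contradicting (F1).
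\end{proof}

\begin{claim}
\label{claim:twist}
There is $k\in[101,120]$ such that $r_{k-1},r_k,r_{k+1}$ are consecutive integers and $z_k$ has infinite order on $V_{k+1}$.
\end{claim}
\begin{proof}[Proof of Claim]
The number $r_j-j\in\{-1,0\}$ is non-decreasing. So it is constant on $[a-1,a+4]$ for $a=101$ or $a=107$. If the claim fails, Lemma \ref{lem:span}(3) shows that $z_a,\ldots,z_{a+4}$ have finite order on $V_{a+4}$. Looking at homology, $z_j$ acts trivially for odd $j$, and $z_j^2$ acts trivially for even $j$.

Relation (B2) at $j=a+2$ gives $\sigma_{a+2}^2=z_{a+3}z_{a+1}$, so $\sigma_i^4=1$ for all $i$. At $j=a+1$ it gives $z_{a+1}z_{a+1}'=\sigma_{a+1}^{-2}$. Hence $z_{a+1}$ commutes with $z'_{a+1}$ and with $\sigma_{a+1}^2$. By (B3) it is central in the image of $P_{a+4}$, and then so are all conjugates of $\sigma_{a+1}^2$. This image is therefore finite, contradicting Proposition \ref{prop:support}(2).
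\end{proof}

Fix this $k$. By Lemma \ref{lem:span}(3), $V_k$ has a non-trivial $B_k$-invariant class. So $\mathcal Z_k$ is a single factor $\langle w\rangle$, we are in case (S), and $r_j=j$ for $k-1\leq j\leq700$. Since $z_k$ is unipotent on homology, it is trivial on $V_k$.

\smallskip
\noindent\textbf{Case 1:} The line $\Q[w]\subset H(F)$ is not $B_{n-2}$-invariant.

We first make three observations on homology.

(a) $[w]\notin H(V_{k-1})$. Otherwise it would be fixed by both $B_k$ and $B_{[k,n-2]}$.

(b) Let $J=[k,2k-1]$. Then $H(V_J)\cap H(V_{k-1})=0$. Indeed, this intersection is fixed by $B_{[k,n-2]}$, so it lies in $H(V_{[k+1,2k]})$ and is fixed by $B_k$. It is then contained in $\Q[w]$, and (a) applies.

(c) $z_k$ acts trivially on $H(V_{k+1})$. Otherwise $z_k-1$ has image $\Q[w]$. Let $H'$ be a proper non-zero $B_{k+1}$-submodule. Pure braids act trivially on the quotient, so $[w]\in H'$. By our hypothesis $H'$ is not a line, so it has dimension $k$. Then $H'\cap H(V_k)$ contains the factor $M_k$ and the vector $[w]$. Thus $H'=H(V_k)$, contradicting Lemma \ref{lem:span}(1).

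By (c), after changing $x$ within $V_kxV_k$, the elements in Lemma \ref{lem:span}(3) for $z_k$ are $u=w^d$ and $v=w^{-d}$, with $d\neq0$. Consider the free group
\[ \overline V=V_{2k-1}/\langle\!\langle V_{k-1}\rangle\!\rangle \]
of rank $k$. The stabilizer of $[1,k-1]$ in $B_{2k-1}$ acts on $\overline V$ by genuine automorphisms, through the representatives which preserve $V_{k-1}$. The image of $V_k$ is cyclic and contains $\xi_k=\overline w^{\,d}$, which is non-trivial by (a). So $z_k$ agrees with conjugation by $\xi_k$ on this image and on all the images of the $\hat b(x)$. By (F1), \emph{$z_k$ acts on $\overline V$ as conjugation by $\xi_k$}.

Let $\gamma_k=z_k$ and $\gamma_{j+1}=\sigma_j\gamma_j\sigma_j^{-1}$. Each $\gamma_j$ with $j\in J$ acts as conjugation by some $\xi_j$. Up to the central factor $z_{k-1}$, the $\gamma_j$ are the standard generators of the group which pushes the block $[1,k-1]$ around the punctures of $J$. So conjugation by $B_J$ permutes them up to conjugacy in $\langle\gamma_j\rangle$, and fixes their product in a suitable order. Thus the $\xi_j$ and their product are periodic classes of $G_J$. By Lemma \ref{lem:span}(2), the $[\xi_j]$ form a basis of $H(\overline V)$. A free factor system carrying the $\xi_j$ therefore has full rank, and if it carries the product it has only one component. So the periodic classes fill $\overline V$.

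By (b), the equivariant map $V_J\to\overline V$ is injective on homology, hence injective. By Lemma \ref{lem:hered} the periodic classes fill $V_J$, a contradiction.

\smallskip
\noindent\textbf{Case 2:} The line $\Q[w]$ is $B_{n-2}$-invariant.

Put $N=5k$. For each block $A\subset[1,N]$ with $|A|\geq k$ we have $[w]\in H(V_A)$. The image of $H(V_A)$ in $H(V_N)/\Q[w]=M_N$ is the space $M_A$ of sum-zero vectors supported on $A$.

\begin{claim}
\label{claim:corank}
Let $A,A'$ be complementary blocks in $[1,N]$ of size at least $k$. Suppose that $w\in V_A$ and that $G_A$ fixes its class. Then the fixed subgroup in $V_N$ of the lift of $G_A$ fixing $w$ is a conjugate of $V_{A'}$. Together with $V_A$ it generates a free factor $W_A$ of corank one.
\end{claim}
\begin{proof}[Proof of Claim]
Write $V_N=\pi_1(R\cup Q)$ as in Proposition \ref{prop:support}(1). Points of $R\cap Q$ which give conjugate lifts to $\Aut(V_A)$ can be slid together, so we assume these lifts pairwise non-conjugate. By Claim \ref{claim:Z}, the fixed subgroup of each is trivial or conjugate to $\langle w\rangle$. The latter occurs at most once, since two lifts fixing $w$ differ by a homomorphism to $\langle w\rangle$.

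So a non-abelian fixed subgroup $U$ of a lift to $\Aut(V_N)$ is the fundamental group of a component of $Q$, with the loop $w$ added if that point belongs to the component. Take $U$ containing a conjugate of $V_{A'}$. As $[w]\in H(V_{A'})$, the loop is present. Then $\langle V_A,U\rangle$ is a free factor of rank $|A|+\rk U-1$.

Suppose that this factor is $V_N$. Then the orthogonal projection $\pi:M_N\to M_A$ preserves the lattice $H_1(V_N;\Z)/\Z[w]$. But if $s$ transposes a puncture of $A$ and one of $A'$, the trace of $\pi s$ is $|A|-2+1/|A|$, which is not an integer. So the factor is proper and $\rk U\leq|A'|$. As $U$ contains a free factor of rank $|A'|$, the two are equal.
\end{proof}

For $A=[1,k]$, the claim shows that $w$ is conjugate into $V_{[k+1,N]}$. Its class is fixed by $B_{[k+1,n-2]}$, so it is conjugate into $V_{[k+2,N+1]}$, and so its class is fixed by $B_{n-2}$. Hence Claim \ref{claim:corank} applies to all blocks of the allowed sizes. We take for each $V_A$ the unique conjugate containing $w$, and represent braids by automorphisms fixing $w$. A braid which preserves $A$ then preserves $W_A$.

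Divide $[1,N]$ into consecutive blocks $A_1,\ldots,A_4$ of size at least $k$, and write $A_{12}=A_1\cup A_2$ and so on. The factors $W_{A_3}$ and $W_{A_4}$ have different images in $M_N$, so their intersection has corank at least two. It contains $\langle V_{A_{12}},V_{A_3},V_{A_4}\rangle$. This is a free factor of corank two, by Claim \ref{claim:corank} and the same argument inside $V_{A_{123}}$. Therefore
\[ W_{A_3}\cap W_{A_4}=\langle V_{A_{12}},V_{A_3},V_{A_4}\rangle,\qquad W_{A_1}\cap W_{A_2}=\langle V_{A_1},V_{A_2},V_{A_{34}}\rangle. \]
The twist $z_{A_{23}}$ preserves both groups, and so preserves the group $W_{A_{12}}$ which they generate. By Lemma \ref{lem:cable} with $j=2k+1$, the group $P_N$ preserves a free factor of corank one in $V_N$, and hence a free splitting. This contradicts Proposition \ref{prop:support}(2).
\end{proof}

\begin{prop}
\label{prop:planar}
In cases {\rm(S)} and {\rm(T)}, $G_l$ acts geometrically on $V_{100}$ for some $l\geq47$.
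\end{prop}
\begin{proof}
Let $k=100$. The decomposition (F5) of $V_k$ has a surface vertex $S$ carrying a lamination. There are fewer than $k$ surface vertices, so $G_k$ preserves $S$. Also $\chi(S)\geq1-k$.

If $G_k$ moves a boundary component, then $S$ is a sphere with $k$ or $k+1$ holes, or a projective plane with $k$ holes. If not, $M_k$ is the only non-trivial factor of $H_1(S;\Q)$ modulo the boundary. It has no invariant symplectic form, so $S$ is non-orientable, necessarily of genus $k$ with one boundary component. In all cases $\chi(S)\leq2-k$. So $S$ is the only vertex carrying laminations, and it is $B_k$-invariant.

In the case of genus $k$, the other vertex groups are cyclic. By Stukow and Szepietowski \cite{ss}, a non-cyclic action of $B_k$ on this surface, for $k\geq14$, is a transvection of the action by twists along a chain or by crosscap transpositions. These are of type (I), and of type (II) with $d=2$, so we are done.

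In the projective case, consider the subsurfaces filled by the pseudo-Anosov pieces of $G_{[1,50]}$ and of $G_{[51,100]}$. These groups commute, and have no common lamination by Proposition \ref{prop:support}(3). So the two subsurfaces are disjoint. They are homeomorphic, hence planar with $\chi\geq-49$. Each component of the first is $G_{50}$-invariant, and a non-trivial action on it must move boundary components. So it is a sphere with $50$ or $51$ holes.

By (B1), dropping a strand if necessary, we obtain in all remaining cases a $G_l$-invariant disc $\Sigma$ with $l\geq49$ holes. The action on it is non-trivial and fixes the outer boundary. It takes values in the commutator subgroup of $B_l/\langle z_l\rangle$, which is $G_l$. By Kordek and Margalit \cite{km}, every non-trivial homomorphism $G_l\to B_l$ with $l\geq7$ extends to an automorphism of $B_l$. So the action on $\Sigma$ is standard up to a homeomorphism. We drop two more strands, so that the complementary component $K_0$ at the outer boundary has non-abelian fundamental group.

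The holes are attached either to distinct complementary components, or all to the same one, which is then $K_0$. By the Mayer--Vietoris sequence, the homology of the complement and that of the dual graph have exactly one non-trivial factor between them. So $G_l$ acts trivially on $K_0$. In the first case the components at the holes have cyclic fundamental group, and we have the space of type (II). In the second case the holes are attached along a single class $c^d$ of $K_0$, with $c$ not a proper power, and we have the space of type (III).

Our action agrees with the model on the graph and on the vertex groups. So the two differ by a cocycle with values in the group of twists \cite{l1}. For type (II) this group is the trivial module $\Z$, and the cocycle vanishes. For type (III) it is $\Z\oplus\Z^l$. By Shapiro's lemma and (B4), $H^1(G_l;\Z^l)=\Z$, and its elements are realized by the parameter $\ell$. Coboundaries only change the marking.
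\end{proof}

\medskip
\noindent\textbf{Step 4: From few strands to all strands.}
In a geometric action, a block $L$ of odd size determines a subsurface $\Sigma_L$. Let $X_L$ be $\Sigma_L$, together with its circles $C_i$ in type (II). A conjugacy class fixed by $G_L$, where $|L|\geq5$, can be homotoped off the interior of $\Sigma_L$, since essential arcs and curves of $\Sigma_L$ have infinite orbits.

\begin{prop}
\label{prop:local}
$G_{21}$ acts geometrically on $\hF$. Moreover, a transvection $T$ of the action of $B_n$ on $\hF$ restricts to the corresponding geometric action of $B_{21}$.
\end{prop}
\begin{proof}
By Propositions \ref{prop:H} and \ref{prop:planar}, $G_{47}$ acts geometrically on some $V_k$. By Proposition \ref{prop:support}(1), it suffices to show that each lift $s:G_{47}\to\Aut(V_k)$, restricted to $G_{21}$, is given by a base point outside $X_{[1,21]}$. We can then attach $Q$ at these points.

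Let $L=[1,21]$ and $L'=[22,42]$. The group $s(G_L\times G_{L'})$ acts on the tree dual to the frontier of $X_L\sqcup X_{L'}$. If one factor contains a hyperbolic element, the other fixes its axis. Otherwise the two factors have a common fixed vertex. Either way, after exchanging $L$ and $L'$ if necessary, $s(G_L)$ fixes a vertex which is not of type $X_L$. It acts on that vertex group by inner automorphisms, hence trivially. So $s|_{G_L}$ is based outside $X_L$. Since $L$ and $L'$ are exchanged by an element of $G_{47}$, this proves the first assertion.

Let $T$ be the resulting geometric action of $B_{21}$. We show that $T(\sigma_1)$ commutes with every $\psi$ which centralizes $\rho(G_{15})$. Put $T'=\psi T\psi^{-1}$. The element $\eta=T(\sigma_i)^{-1}T'(\sigma_i)$ does not depend on $i\leq14$. For $L=[1,5]$ and $L=[6,10]$, let $U_L$ be the fundamental group of the complement of $X_L$. Its classes are fixed by $G_L$, so it lies in the complement of $X_L$ in the model for $T'$ as well. Hence $\eta$ is inner on $U_L$. These two groups generate $\hF$ and have non-abelian intersection, so $\eta=1$.

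The element $\theta=T(\sigma_1)^{-1}\rho(\sigma_1)$ centralizes $\rho(G_{21})$. By the above it also commutes with $\rho(\sigma_j)$ for $j\geq16$. So it centralizes $\rho(B_n)$, and $T(\sigma_i)=\rho(\sigma_i)\theta^{-1}$ is the required transvection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the model for $B_{21}$, let $\alpha_i$ be the $i$-th curve of the chain in type (I), and the curve around the holes $i,i+1$ in the other types. Let $Y_1$ be the one-edge splitting of $\hF$ dual to $\alpha_1$. The Dehn twist $T(\sigma_1)^2$ twists along $\alpha_1$, and otherwise at most along $c$. So $Y_1$ is a collapse of its canonical splitting, which has at most four edges. Hence $G_{[3,n]}$ preserves $Y_1$. So do $\sigma_1$, $\sigma_3$ and $z_3$, as we see in the model. Thus the centralizer of $\sigma_1$ preserves $Y_1$, and conjugation defines a splitting $Y_i$ for each $\sigma_i$.

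Any two generators, and any twenty consecutive generators, can be simultaneously conjugated to standard generators of $B_{21}$. So we can read the following from the model. If $|i-j|>1$, then $Y_i$ and $Y_j$ are compatible. The edges of $Y_{i\pm1}$ which cross an edge $e$ of $Y_i$ are exactly those on the axis of the stabilizer of $e$.

Let $Y_{\rm odd}$ and $Y_{\rm even}$ be the common refinements of the $Y_i$ with $i$ odd and even. Let $\mathcal C\subset Y_{\rm odd}\times Y_{\rm even}$ be Guirardel's core \cite{g}. Since every edge is crossed, the trees have no common collapse. So $\mathcal C$ is a simply connected square complex with connected fibers, whose squares are the crossing pairs of edges. The fiber over the midpoint of an edge $e$ is the axis of its stabilizer. Therefore every edge of $\mathcal C$ lies in exactly two squares, and $\hF$ acts freely away from the vertices.

Deleting small neighborhoods of the vertices from $\mathcal C/\hF$ leaves a compact surface $N$. It is a regular neighborhood of curves $\alpha_1,\ldots,\alpha_{n-1}$ dual to the $Y_i$. We have $\hF=\pi_1(N\cup K)$, where $K$ is a disjoint union of graphs realizing the vertex stabilizers. If we keep only twenty consecutive curves, their dual square complex is the core of the corresponding trees. So the decomposition into their neighborhood and its complement is the one in the model for $B_{21}$.

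In type (I), $N$ is a neighborhood of a chain, and the $T(\sigma_i)$ are the twists along its curves, all in the same direction. Hence $T$ is of type (I).

In the other types $N$ is planar. Its boundary consists of an outer curve, $n$ holes, and $n-3$ rectangles, one inside each $\alpha_i$ between $\alpha_{i-1}$ and $\alpha_{i+1}$. Each hole or rectangle is already a boundary component for some twenty consecutive curves. So a disc is attached to each rectangle, and filling these in gives a disc $\Sigma$ with $n$ holes. In type (II) each hole likewise carries its own circle with degree $d$, and $T(\sigma_i)$ is the half twist. Hence $T$ is of type (II).

In type (III) the holes are essential and freely homotopic to one another. Cap the outer boundary if it is inessential. The surface is then $\pi_1$-injective and has no essential annulus between boundary components, so these homotopies can be pushed into $K$. Thus all holes are attached along one loop $c^d$. Each $T(\sigma_i)$ is the half twist composed with twists by powers of $c$ at the holes $i$ and $i+1$. Reparametrizing the holes in turn removes the twist at the hole $i+1$, and the braid relations make the remaining exponents equal. Hence $T$ is of type (III).

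This proves the outer case. In the other case $F_2$ is elliptic in every $Y_i$, so it fixes a vertex of $\mathcal C$ and lies in a fixed component of $K$. We put the base point there. Then $\rho$, $T$ and $\theta$ are represented by automorphisms fixing $F_2$ pointwise, and they descend to $\hF/\langle\!\langle F_2\rangle\!\rangle=F$. Attach two discs to $K$ to kill $F_2$, and replace that component by a graph realizing the image of its fundamental group in $F$. This does not change the fundamental group $F$ of the whole space, and gives the required based model.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
Consider a model of type (II) or (III). The holes are essential, since otherwise $P_n$ acts through an abelian group. So $X$ is aspherical, and $\chi(X)=\chi(\Sigma)$ gives $\chi(K)=0$. If the outer boundary were attached to a contractible component, we would be in type (III). Then $\pi_1(X)$ would have $n+1$ generators and one relator whose homology class is divisible by $n$, which is impossible for $F_n$.

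So we may take $K$ to be a union of circles. By the theorem of Shenitzer and Swarup (see \cite{wi}), freeness requires that some circle be covered by exactly one essential boundary component, with degree one. In type (II) this is $K_0$ or a circle $C_i$, giving (1) or (2). In type (III) it is the circle at the outer boundary. Taking for $t_i$ the standard path from the outer boundary to the $i$-th hole, the two choices of base point give (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mcg}]
The mapping class group is perfect, so a non-trivial action is non-trivial on homology. A non-trivial representation of dimension at most $3g-3$ has the symplectic representation as a factor \cite{kszz}. Restrict the action to $B_n$, where $n=2g+2$, acting by twists along a maximal chain. By Theorem \ref{thm:main} we obtain a transvection of an action of type (I), since pure braids act unipotently on homology in types (II) and (III).

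Cap the inessential boundary components of $\Sigma$. The result is $\pi_1$-injective in $X$, so it is not closed. In this surface $z_{n-1}$ moves the curve $\alpha_{n-1}$, so $[z_{n-1},\sigma_{n-1}]$ acts non-trivially on $F_m$. But on the closed surface $z_{n-1}$ is the hyperelliptic involution, which commutes with $\sigma_{n-1}$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ac} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979).
\bibitem{bl} H. Bass and A. Lubotzky, \emph{Linear-central filtrations on groups}, Contemp. Math. \textbf{169} (1994).
\bibitem{bfh} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $\Out(F_n)$ I}, Ann. of Math. \textbf{151} (2000).
\bibitem{bh} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. \textbf{135} (1992).
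\bibitem{br} M. Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, LMS Lecture Note Ser. \textbf{368} (2010).
\bibitem{ca} F. Castel, \emph{Geometric representations of the braid groups}, Ast\'erisque \textbf{378} (2016).
\bibitem{ckm} L. Chen, K. Kordek and D. Margalit, \emph{Homomorphisms between braid groups}, arXiv:1910.00712.
\bibitem{cm} L. Chen and A. Mukherjea, \emph{From braid groups to mapping class groups}, Math. Z. \textbf{303} (2023).
\bibitem{cl} M. Cohen and M. Lustig, \emph{The conjugacy problem for Dehn twist automorphisms of free groups}, Comment. Math. Helv. \textbf{74} (1999).
\bibitem{cp} J. Crisp and L. Paris, \emph{Representations of the braid group by automorphisms of groups, invariants of links, and Garside groups}, Pacific J. Math. \textbf{221} (2005).
\bibitem{dm} J. Dixon and B. Mortimer, \emph{Permutation Groups}, Springer (1996).
\bibitem{d} M. Dunwoody, \emph{Cutting up graphs}, Combinatorica \textbf{2} (1982).
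\bibitem{ds} J. Dyer and G. P. Scott, \emph{Periodic automorphisms of free groups}, Comm. Algebra \textbf{3} (1975).
\bibitem{fh} M. Feighn and M. Handel, \emph{The recognition theorem for $\Out(F_n)$}, Groups Geom. Dyn. \textbf{5} (2011).
\bibitem{f} E. Formanek, \emph{Braid group representations of low degree}, Proc. London Math. Soc. \textbf{73} (1996).
\bibitem{fp} K. Fujiwara and P. Papasoglu, \emph{JSJ-decompositions of finitely presented groups and complexes of groups}, Geom. Funct. Anal. \textbf{16} (2006).
\bibitem{g} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).
\bibitem{gh} V. Guirardel and C. Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, Geom. Topol. \textbf{26} (2022).
\bibitem{gl} V. Guirardel and G. Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. \textbf{9} (2015).
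\bibitem{hm} M. Handel and L. Mosher, \emph{Subgroup decomposition in $\Out(F_n)$}, Mem. Amer. Math. Soc. \textbf{264} (2020).
\bibitem{hk} S. Hensel and D. Kielak, \emph{Nielsen realization by gluing: limit groups and free products}, Michigan Math. J. \textbf{67} (2018).
\bibitem{hw} C. Horbez and R. Wade, \emph{Commensurations of subgroups of $\Out(F_N)$}, Trans. Amer. Math. Soc. \textbf{373} (2020).
\bibitem{i1} T. Ito, \emph{The classification of Wada-type representations of braid groups}, arXiv:1105.2633.
\bibitem{i2} T. Ito, \emph{Actions of the $n$-strand braid groups on the free group of rank $n$ which are similar to the Artin representation}, arXiv:1406.2411.
\bibitem{kszz} J. Kaufmann, N. Salter, Z. Zhang and X. Zhong, \emph{Linear representations of the mapping class group of dimension at most $3g-3$} (2025).
\bibitem{km} K. Kordek and D. Margalit, \emph{Homomorphisms of commutator subgroups of braid groups}, Bull. London Math. Soc. \textbf{54} (2022).
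\bibitem{klv} S. Krsti\'c, M. Lustig and K. Vogtmann, \emph{An equivariant Whitehead algorithm and conjugacy for roots of Dehn twist automorphisms}, Proc. Edinburgh Math. Soc. \textbf{44} (2001).
\bibitem{l1} G. Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata \textbf{114} (2005).
\bibitem{l2} G. Levitt, \emph{Counting growth types of automorphisms of free groups}, Geom. Funct. Anal. \textbf{19} (2009).
\bibitem{ll} G. Levitt and M. Lustig, \emph{Automorphisms of free groups have asymptotically periodic dynamics}, J. Reine Angew. Math. \textbf{619} (2008).
\bibitem{lin} V. Lin, \emph{Braids and permutations}, arXiv:math/0404528.
\bibitem{pv} B. Perron and J. P. Vannier, \emph{Groupe de monodromie g\'eom\'etrique des singularit\'es simples}, Math. Ann. \textbf{306} (1996).
\bibitem{ss} M. Stukow and B. Szepietowski, \emph{Geometric representations of the braid group on a nonorientable surface}, arXiv:2408.04707.
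\bibitem{sy} I. Sysoeva, \emph{Dimension $n$ representations of the braid group on $n$ strings}, J. Algebra \textbf{243} (2001).
\bibitem{w} M. Wada, \emph{Group invariants of links}, Topology \textbf{31} (1992).
\bibitem{wi} H. Wilton, \emph{One-ended subgroups of graphs of free groups with cyclic edge groups}, Geom. Topol. \textbf{16} (2012).
\end{thebibliography}
\end{document}
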